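\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\sR}{\mathsf R}
\newcommand{\st}{\mathsf t}
\newcommand{\ve}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Localization Length of Random Band Matrices\\ from the Bulk to the Spectral Edge}
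\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the localization length of the complex Wegner orbital model with band width $W$ is $(1+o(1))\,8\pi^2\rho(E)^2W^2$, where $\rho$ is the semicircle density. This holds down to distance $W^{-4/5}(\log W)^{33}$ from the spectral edge, with matching upper and lower bounds on the fractional moments of the Green's function. When all blocks have equal variance, we also show that the eigenvectors in the edge window have mean width $O(W^{6/5})$. The proofs use a moving absorbing boundary and an isospectral shift.
\end{abstract}

\section{Introduction}

Fix $v>0$. Let $V_j$ be GUE matrices and $T_j$ complex Ginibre matrices, all independent and of size $W\times W$, with $\EE|(V_j)_{ab}|^2=v/W$ and $\EE|(T_j)_{ab}|^2=1/W$. The Wegner orbital model is the matrix of size $N=nW$ given by
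\begin{equation}\label{eq:H}
H=\begin{bmatrix}V_1&-T_1^*\\-T_1&V_2&\ddots\\&\ddots&\ddots&-T_{n-1}^*\\&&-T_{n-1}&V_n\end{bmatrix}.
\end{equation}
The normalization of Cipolloni, Peled, Schenker and Shapiro \cite{CPSS} is $v=1/2$, and that of Yau and Yin \cite{YY} corresponds to $v=1$. Let $G(x,y;E)$ be the $(x,y)$ block of $(H-E)^{-1}$, and put
\begin{equation}\label{eq:gamma}
\Sigma=v+2,\qquad \rho(E)=\frac{\sqrt{4\Sigma-E^2}}{2\pi\Sigma},\qquad \gamma(E)=\frac1{8\pi^2\rho(E)^2W}.
\end{equation}

\begin{thm}\label{thm:intro}
Let $s\in(0,1)$. There are $C$ and $W_0$ such that, for $W\ge W_0$, all $n$, all $1\le x,y\le n$ and all real $E$ with $|E|\le2\sqrt\Sigma-W^{-4/5}(\log W)^{33}$,
\[
W^{-C}e^{-(1+\frac C{\log W})\mu|x-y|}\le\EE\|G(x,y;E)\|^s\le W^Ce^{-(1-\frac C{\log W})\mu|x-y|},\qquad \mu=\frac{s(2-s)}2\gamma(E).
\]
\end{thm}

The typical decay rate is $\gamma(E)$ per block, so the localization length is asymptotic to $8\pi^2\rho(E)^2W^2$ sites. At distance $\kappa$ from the edge this is of order $\kappa W^2$, and it reaches $W^{6/5}$ at $\kappa=W^{-4/5}$. Section~\ref{sec:main} contains the precise statements, including a theorem on the edge window for $v=1$.

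\subsection{Background}

Exponential decay of $\EE\|G\|^s$ for some $s<1$ implies exponential and dynamical localization \cite{AM,ASFH}. For a band matrix the question is how the rate depends on $W$ and $E$. The supersymmetric calculation of Fyodorov and Mirlin \cite{FM} predicts a localization length proportional to $\rho(E)^2W^2$. The Dorokhov--Mello--Pereyra--Kumar (DMPK) theory of disordered wires, reviewed in \cite{Be}, predicts a log-normal transmission through a long sample, which accounts for the factor $s(2-s)$. The first prediction must break down at $\kappa\asymp W^{-4/5}$, where the length should saturate at $W^{6/5}$; see \cite{So,FLD}.

\subsection{Our approach: a moving absorbing boundary and an isospectral shift}

The upper bounds of \cite{Sch,CPSS,CS,D1} come from a lower bound on the fluctuations of $\log\|G\|$. To get the constant we compute these fluctuations. We switch on the blocks of $H$ one after another by Brownian motion, and replace the variance that is still missing by its mean-field self-energy. This is a complex potential, so it acts as an absorbing boundary that travels along the chain. The current $J$ sent into the boundary by a source in the first block is nearly a martingale, and $\log J$ is nearly a Brownian motion with variance $4\gamma$ and drift $-2\gamma$ per block.

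Interpolation along characteristics is a known tool \cite{vSW}, and the hierarchy of resolvent loops that it generates is that of Yau and Yin \cite{YY}. There all blocks are switched on together. In our sequential flow only the two blocks at the boundary enter the equations, and they forget the rest of the chain after about $\rho^{-1/2}$ steps. We can therefore continue the flow for many localization lengths. The errors are controlled by
\[
\Theta=W\rho(E)^{5/2},
\]
which is the ratio of the localization length $1/\gamma$ to this memory length, up to a constant.

In the edge window $\Theta$ is not large, and we return to the Mermin--Wagner idea of \cite{Sch,CPSS}: deform the matrix at small cost and follow the effect. For $v=1$ there is a deformation that costs nothing away from the ends of the chain. It is a Toda flow \cite{DLNT} that slides one eigenvector along the chain and fixes the spectrum. The invariance of Gaussian Jacobi ensembles under such flows is familiar for $W=1$ \cite{Sp}.

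\subsection{Prior results on random band matrices}

The localization length was bounded by $W^8$ in \cite{Sch}, by $W^7$ in \cite{PSSS}, and by $W^4$ in \cite{CPSS,CS}. Drogin \cite{D1} reached $CW^2$ for a broad class of real band matrices, with an unspecified constant that is uniform on compact sets of energies. The block Anderson model is treated in \cite{D2,Yin}, and Poisson statistics in \cite{FZ}. Bulk delocalization for $W\gg N^{1/2}$ is proved in \cite{YY,ER}.

Ghosal and Remy \cite{GR} describe the critical regime $n\asymp W$ at a fixed bulk energy through the DMPK diffusion. In that regime our Proposition~\ref{prop:main} is what a DMPK description predicts, and we claim no priority for this special case. Their main theorems do not concern decay rates or the edge.

Sodin \cite{So} located the transition of the extreme eigenvalue statistics at $W\asymp N^{5/6}$. Yang and Yin \cite{YaY} proved, for periodic band matrices and up to small powers, that eigenvectors are delocalized when $N\ll\kappa W^2+W^{6/5}$. They left matching upper bounds on the localization length as an open problem. For a continuum model with white-noise potential, Grabsch \cite{Gr} recently derived exact Lyapunov exponents and related the smallest one to the density of states. As far as we know, Theorem~\ref{thm:intro} is the first proof of the exact decay rate for \eqref{eq:H}, and Theorems~\ref{thm:main} and~\ref{thm:edge} are the first upper bounds that see the shrinking of the localization length at the edge.

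\subsection{Organization of the paper}

Section~\ref{sec:main} states the results. Section~\ref{sec:red} reduces Theorem~\ref{thm:main} to one estimate on a chain of polynomial length, which is proved in Section~\ref{sec:flow}. Section~\ref{sec:edge} treats the edge window and can be read on its own. Three technical lemmas are proved in Appendix~\ref{sec:app}.

\subsection{Notations and conventions}

We write $P_k$ for the projection onto block $k$, $H_{kl}$ for the blocks of $H$, and $\langle B\rangle=W^{-1}\tr B$. For a $W\times W$ matrix $A$, the symbol $AP_k$ means $A$ placed in block $(k,k)$. Eigenvalues in increasing order and normalized eigenvectors are $E_\alpha$ and $\psi_\alpha$; the spectrum is almost surely simple. Constants $C,c>0$ depend only on $v$, and $a\asymp b$ means $cb\le a\le Cb$. The quadratic variation of a real or complex martingale $M$ is $[M]=\int|dM|^2$.

\section{Main results}\label{sec:main}

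To treat moments and logarithms together, set
\[
F_s(X)=\log\EE X^s,\quad\mu_s=\tfrac12s(2-s)\gamma\quad(s>0),\qquad\qquad F_0(X)=\EE\log X,\quad\mu_0=\gamma .
\]

\begin{thm}\label{thm:main}
There are $C$ and $W_0$ with the following property. Let $W\ge W_0$, let $|E|<2\sqrt\Sigma$ satisfy $\Theta\ge(\log W)^{40}$, and let $0\le s\le1-1/W$. Then for all $n$ and $1\le x,y\le n$,
\begin{equation}\label{eq:main}
\Big|F_s\big(\|G(x,y;E)\|\big)+\mu_s|x-y|\Big|\le C\log W+C\,\Theta^{-1/40}\gamma\,|x-y|.
\end{equation}
\end{thm}

Since $\Theta\asymp W\kappa^{5/4}$, this contains Theorem~\ref{thm:intro}. The case $s=0$ identifies the inverse localization length $-\lim_n n^{-1}\EE\log\|G(1,n;E)\|$ as $\gamma(1+O(\Theta^{-1/40}))$.

\begin{cor}[Dynamical localization]\label{cor:dyn}
Let $W\ge W_0$, let $I$ be a compact interval of energies as in Theorem~\ref{thm:main}, and put $\gamma_I=\min_I\gamma$. For a site $i$ in block $x$ and a site $j$ in block $y$,
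\[
\EE\sup_t\big|\big(e^{-itH}\mathbf 1_I(H)\big)_{ij}\big|\le\EE\sum_{E_\alpha\in I}|\psi_\alpha(i)\psi_\alpha(j)|\le W^C\exp\Big(-\Big(\frac12-\frac C{\log W}\Big)\gamma_I|x-y|\Big).
\]
\end{cor}

For the edge window we measure the width of a unit vector $\psi$, in blocks, by
\[
\wid(\psi)=\sum_{x,y}|x-y|\,\|P_x\psi\|^2\|P_y\psi\|^2 .
\]
By Markov's inequality, all but $1/K$ of the mass of $\psi$ lies within distance $K\wid(\psi)$ of some block.

\begin{thm}\label{thm:edge}
Let $v=1$ and $I_\kappa=\{E:|E|\ge2\sqrt3-\kappa\}$. For all $W$ and $n$,
\begin{equation}\label{eq:all}
\frac1N\,\EE\sum_\alpha\wid(\psi_\alpha)\le2W .
\end{equation}
There are absolute constants $C,c>0$ such that, if $CW^{-4/5}\le\kappa\le1$ and $n\ge C\kappa^{-1/4}$, then
\begin{equation}\label{eq:edge}
\EE\sum_{E_\alpha\in I_\kappa}\wid(\psi_\alpha)\le CnW^2\kappa^{5/2},\qquad\EE\,\#\{\alpha:E_\alpha\in I_\kappa\}\ge cnW\kappa^{3/2}.
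\end{equation}
\end{thm}

So the mean width in $I_\kappa$ is $O(\kappa W)$ blocks. For $\kappa=CW^{-4/5}$ it is $O(W^{6/5})$ sites. In this sense edge eigenvectors are localized as soon as $W/N^{5/6}\to0$, with no logarithmic loss.

\begin{rem}[What is not proved]
One expects exponential decay of the Green's function at rate at least $cW^{-1/5}$ per block at every energy in the edge window, for every $v$. We do not prove this. Theorem~\ref{thm:main} stops a logarithmic factor short of the window. Theorem~\ref{thm:edge} covers the window, but only for $v=1$ and only on average over eigenvectors. We also do not treat real or non-Gaussian entries.
\end{rem}

\section{Proof of Theorem \ref{thm:main}}\label{sec:red}

In Sections~\ref{sec:red} and~\ref{sec:flow} and in the appendix, $W$ is large and $E,s$ are as in Theorem~\ref{thm:main}. Put
\[
\ell=\Theta^{1/20}\ge(\log W)^2,\qquad n_0=\lfloor\ell/\gamma\rfloor,\qquad\ve=e^{-\ell^2}.
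\]
Then $\Theta\le n_0\le W^2$. A union of $W^C$ events of probability $e^{-c\ell^2}$ has probability of the same form.

\subsection{Reduction to a chain of polynomial length}

For matrices $A,B$ with $\Im A,\Im B\ge0$, let $G_n^{A,B}$ be the $(1,n)$ block of $(H-E-AP_1-BP_n)^{-1}$. Define
\[
\st_n=\|G_n^{i,i}\|\le1,\qquad f(n)=F_s(\st_n).
\]
The next lemma says that $f$ is nearly additive and that boundary conditions hardly matter. It is a two-sided version of the finite-volume criteria of \cite{ASFH}, and is proved in Appendix~\ref{sec:app}.

\begin{lem}\label{lem:glue}
For all deterministic $A,B$ as above and $n,n'\ge1$:
\begin{enumerate}
\item[(a)] $\st_n\le(2+\|A\|)(2+\|B\|)\,\|G_n^{A,B}\|$.
\item[(b)] $F_s(\|G_{n+4}^{A,B}\|)\le f(n)+C\log W$, and $F_s(\|G_n^{A,B}\|)\le C\log W$ for $n\le4$.
\item[(c)] $f(n+n'+5)\le f(n)+f(n')+C\log W$.
\item[(d)] $f(n+n'+3)\ge f(n)+f(n')-C\log W$.
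\end{enumerate}
\end{lem}

We also use the standard a-priori bound. For every deterministic matrix $B$,
\begin{equation}\label{eq:apriori}
\EE\|(V_1-B)^{-1}\|^{1-1/(2W)}\le W^C,\qquad\EE\|T_1^{-1}\|\le W^C .
\end{equation}
Indeed, for a unit vector $u$ the Schur complement formula gives $u^*(V_1-B)^{-1}u=(u^*V_1u-\alpha)^{-1}$, with $\alpha$ independent of the Gaussian $u^*V_1u$. Polarization then bounds all matrix entries. Each column of $T_1^{-1}$ has norm equal to the inverse modulus of a complex Gaussian of variance $1/W$.

\subsection{The main estimate}

Let $m$ be the root of
\[
(\Sigma+\ve)m^2+Em+1=0
\]
in the upper half plane, and put $\eta=\Im m$. Then $|m|^{-2}=\Sigma+\ve$ and $\eta=\pi\rho\,(1+O(\ve W))$. In particular $\eta<1$ and $W\eta^{5/2}\asymp\Theta=\ell^{20}$. Let $V'$ be an independent GUE matrix with entry variance $1/W$, and put $\widehat G_n=G_n^{V',m}$.

\begin{prop}\label{prop:main}
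Let $n\le2n_0$. The matrix $\widehat G_n$ can be realized on a filtered probability space so that the following holds. For every unit vector $e\in\mathbb C^W$ there are a continuous real martingale $M$ with $M_0=0$ and an event $\Omega$ with $\PP(\Omega^c)\le e^{-c\ell^2}$, on which
\[
\log\|e^*\widehat G_n\|^2=M_n-2\gamma n+O(\ell^{-2}),\qquad[M]_n=4\gamma n+O(\ell^{-2}).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Stop $M$ when $[M]$ reaches $4\gamma n+1$; this changes nothing on $\Omega$. The variable $Z=\exp(\frac s2M_n-\frac{s^2}8[M]_n)$ has mean one and $\EE Z^2\le e^{C\ell}$. Hence $\EE[Z;\Omega]\asymp1$, and similarly $\EE[M_n;\Omega]=O(1)$. Therefore
\begin{equation}\label{eq:mom}
\EE\big[\|e^*\widehat G_n\|^s;\Omega\big]\asymp e^{-\mu_sn}\quad(s>0),\qquad\EE\big[\log\|e^*\widehat G_n\|;\Omega\big]=-\gamma n+O(1).
\end{equation}
We claim that
\begin{equation}\label{eq:finite}
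|f(n)+\mu_sn|\le C\log W\qquad(1\le n\le n_0).
\end{equation}

For the upper bound, Lemma~\ref{lem:glue}(a) gives $\st_n\le3(2+\|V'\|)\|\widehat G_n\|$. If $s>0$, bound $\|\widehat G_n\|$ by the sum of $\|e^*\widehat G_n\|$ over a basis. Apply \eqref{eq:mom} on the event where $\|V'\|\le W$ and all the corresponding events $\Omega$ occur. The complement has probability at most $e^{-c\ell^2}\le e^{-\mu_sn}$, and there we use $\st_n\le1$. If $s=0$, use $\log\st_n\le0$ off $\Omega$ and $\|\widehat G_n\|\le\|e^*\widehat G_n\|/|e^*u|$ on $\Omega$. Here $u$ is a top left singular vector. Its direction is uniform by unitary invariance, so $\EE\log(1/|e^*u|)\le C\log W$.

For the lower bound, Lemma~\ref{lem:glue}(b), applied conditionally on $V'$, gives $f(n)\ge F_s(\|\widehat G_{n+4}\|)-C\log W$. For $s>0$ we conclude by \eqref{eq:mom}. For $s=0$ we must also control $\Omega^c$. Solving the three-term recursion for the last block column of the resolvent gives
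\[
-\log\|\widehat G_{n+4}\|\le C\log(2+\|V'\|)+C\sum_k\log\big(2+\|V_k\|+\|T_k\|+\|T_k^{-1}\|\big).
\]
The right side has $L^2$ norm at most $W^C$, so $\Omega^c$ contributes $O(1)$. This proves \eqref{eq:finite}.

Cut a chain of $d$ blocks into at most $1+2d/n_0$ pieces of length at most $n_0$, separated by five or by three blocks. Parts (c) and (d) of Lemma~\ref{lem:glue} give
\[
|f(d)+\mu_sd|\le C(1+d/n_0)\log W\le C\log W+C\Theta^{-1/40}\gamma d .
\]
Finally, let $x\le y$ and $d=y-x+1$. By the Schur complement formula, $G(x,y;E)$ is $G_d^{A,B}$ for the blocks $x,\dots,y$. The matrices $A,B$ are Hermitian and independent of these blocks. By \eqref{eq:apriori}, $\log(2+\|A\|)$ and $\log(2+\|B\|)$ have mean at most $C\log W$. Part (b) gives the upper bound in \eqref{eq:main}. Part (a) and Jensen's inequality give the lower bound. The case $x>y$ follows by taking adjoints.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dyn}]
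We recall the spectral averaging argument (cf.\ \cite{ASFH}). Let $i\ne j$, and let $\varrho$ be the density of the diagonal entry $\xi$ of $H$ at site $i$. The resolvent entries have the form $G_{ii}=(\xi-\sigma(E))^{-1}$ and $G_{ji}=\phi(E)G_{ii}$, where $\sigma$ and $\phi$ do not depend on $\xi$. The eigenvalues solve $\sigma(E)=\xi$, and there $|\psi(i)|^2=1/\sigma'(E)$ and $\psi(j)=\phi(E)\psi(i)$. Hence
\[
\EE\sum_{E_\alpha\in I}|\psi_\alpha(i)|^{2-s}|\psi_\alpha(j)|^s=\EE\int_I\varrho(\sigma(E))|\phi(E)|^s\,dE\le C\sqrt W\int_I\EE|G_{ji}(E)|^s\,dE,
\]
because $\varrho(a)\le C\sqrt W\,\EE|\xi-a|^{-s}$ for real $a$. The same holds with $i$ and $j$ exchanged. Apply the Cauchy--Schwarz inequality, and then Theorem~\ref{thm:main} with $s=1-1/W$.
\end{proof}

\section{The proof of the main estimate, Proposition \ref{prop:main}}\label{sec:flow}

\subsection{The flow}

Define a symmetric $n\times n$ variance matrix $S(t)$, $0\le t\le n$, with $S(0)=0$. \emph{Step $j$} is the time interval $[j-1,j]$. In step $1$ we set $\dot S_{11}=v+1$. In step $j\ge2$ we set $\dot S_{jj}=v$ and $\dot S_{j,j-1}=\dot S_{j-1,j}=1$. All other entries of $\dot S$ vanish. During step $j$ the blocks $j-1$ and $j$ are \emph{active} (only block $1$ if $j=1$), earlier blocks are \emph{retired}, and later blocks are \emph{dormant}.

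Let $H_t$ be the Hermitian Gaussian process with $H_0=0$, independent increments, and
\begin{equation}\label{eq:cov}
dH\,B\,dH=\sum_{k,l}\dot S_{kl}\langle BP_l\rangle P_k\,dt,\qquad|\tr(B\,dH)|^2=\frac1W\sum_{k,l}\dot S_{kl}\|P_kBP_l\|_{\HS}^2\,dt .
\end{equation}
At time $n$ it has the law of $H-V'P_1$. Put
\[
w_k(t)=\Sigma+\ve-\sum_lS_{kl}(t),\qquad R_t=\Big(H_t-E-m\sum_kw_k(t)P_k\Big)^{-1}.
\]
At time $t=j-1+\theta$ in step $j$ we have $w_j\ge1$ and $w_{j-1}=1-\theta+\ve$, while retired blocks have $w_k=\ve$. The equation for $m$ gives $R_0=m$. Dormant blocks are decoupled, and $R=m$ on them. It\^o's formula gives
\begin{equation}\label{eq:ito}
dR=-R\,dH\,R+R\cD R\,dt,\qquad\cD=\sum_{k,l}\dot S_{kl}\delta_lP_k,\qquad\delta_l=\langle RP_l\rangle-m .
\end{equation}
With $Y=\eta\sum_kw_kP_k$ we have the Ward identity $\Im R=RYR^*=R^*YR$. Thus $\sR=Y^{1/2}RY^{1/2}$ satisfies
\begin{equation}\label{eq:ward}
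\sR\sR^*=\sR^*\sR=\Im\sR,\qquad\|\sR\|\le1 .
\end{equation}

For a tensor $F$ with $r$ block indices, let
\[
|F|_t=\max_{k_1,\dots,k_r\text{ active}}w_{k_1}\cdots w_{k_r}|F_{k_1\dots k_r}|,\qquad\omega(t)=\sum_{k,l}\frac{\dot S_{kl}}{w_kw_l}.
\]
Contracting one index of $F$ with one index of $F'$ through $\dot S$ gives $|F\dot SF'|_t\le\omega|F|_t|F'|_t$. The integral of $\omega$ over a step is at most $C\log(1/\ve)=C\ell^2$. The only purpose of $\ve$ is to make this integral finite.

\subsection{The deterministic propagators}

Let $\cL(t)=(m^{-2}-S(t))^{-1}$. At time $j-1+\theta$ in step $j\ge2$, define on the two active blocks
\[
\cK=\begin{pmatrix}1&-\theta\\-\theta&\Sigma-v\theta\end{pmatrix}^{-1}.
\]
The entries of $\cK$ are bounded, since $\Sigma-v\theta-\theta^2\ge1$. Both matrices are symmetric and solve $\dot\cM=\cM\dot S\cM$. In either case the propagator of $\dot x=\cM\dot Sx$ is
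\begin{equation}\label{eq:U}
U(t,u)=\cM(t)\cM(u)^{-1}=1+\cM(t)\big(S(t)-S(u)\big).
\end{equation}
For a matrix $B$, let $B\circ F$ be the sum of the $r$ tensors obtained by applying $B$ to one index of $F$. The next two lemmas are proved in Appendix~\ref{sec:app}.

\begin{lem}\label{lem:L}
If $k$ is active at time $t$, then $|\cL_{kl}(t)|\le Ce^{-c\sqrt\eta|k-l|}$ for all $l$.
\end{lem}

\begin{lem}\label{lem:duh}
Either let $\cM=\cL$, $[t_0,t_1]=[0,n]$ and $\lambda=\eta^{-1/2}$, or let $\cM=\cK$, $[t_0,t_1]$ a step $j\ge2$ and $\lambda=1$. Suppose that a tensor of order $r\le3$ satisfies
\[
dF=(\cM\dot S)\circ F\,dt+D\,dt+dN
\]
on $[t_0,t_1]$, where $N$ is a continuous martingale, and $D$ and $dN$ vanish when an index is dormant. Suppose that, up to a stopping time $\tau$, the active components satisfy $(w_{k_1}\cdots w_{k_r})^2\,d[N_{k_1\dots k_r}]\le\sigma^2\omega\,dt$ with $\sigma$ deterministic. Then, outside an event of probability $e^{-\ell^2}$, for all $t\le\tau$,
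\[
\big|F(t)-U(t,t_0)^{\otimes r}F(t_0)\big|_t\le C\ell^2\Big(\lambda^{1/2}\sigma+\lambda\sup_{u\le t}\frac{|D(u)|_u}{\omega(u)}\Big).
\]
In the second case we also have $|U(t,t_0)^{\otimes r}F(t_0)|_t\le C|F(t_0)|_{t_0}$.
\end{lem}

\subsection{The loops}

A \emph{loop} is a normalized trace of an alternating product of resolvents and block projections. We need
\[
\Lambda_{kl}=\langle RP_kRP_l\rangle,\qquad\Xi_{klp}=\langle RP_kRP_lRP_p\rangle,\qquad K_{kl}=\langle RP_kR^*P_l\rangle .
\]
It\^o's formula produces three kinds of terms. In \emph{martingale terms} one $R$ is replaced by $-R\,dH\,R$. In \emph{insertions} one $R$ is replaced by $R\cD R$; for $R^*$ take adjoints. The cross-variations of two resolvents are evaluated by \eqref{eq:cov}. Writing $dN$ and $I$ for the first two kinds, we get
\begin{equation}\label{eq:hier}
\begin{aligned}
d\delta&=\Lambda\dot S\delta\,dt+dN,&d\Lambda&=\Lambda\dot S\Lambda\,dt+I\,dt+dN,\\
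d\Xi&=(\Lambda\dot S)\circ\Xi\,dt+I\,dt+dN,\qquad&dK&=K\dot SK\,dt+I\,dt+dN .
\end{aligned}
\end{equation}
Each insertion is a loop with one more resolvent, contracted with $\dot S\delta$ or $\dot S\bar\delta$. All these terms vanish when an index is dormant.

\begin{lem}\label{lem:loops}
Outside an event of probability $3e^{-\ell^2}$, for all $t\le n$,
\begin{equation}\label{eq:loops}
|\delta|_t\le\frac{\ell^3}{W\eta},\qquad|\Lambda-\cL|_t\le\frac{\ell^6}{W\eta^2},\qquad|\Xi|_t\le C_1\eta^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $\tau$ be the first time at which one of the three bounds is attained, and let $t\le\tau$. The large constant $C_1$ is chosen below. Let $P$ be the projection onto the active blocks.

The key point is that $P(\Im\sR)P$ is much smaller than $P\sR P$ near the edge. By \eqref{eq:ward},
\begin{equation}\label{eq:HS1}
\|P\sR P\|_{\HS}^2\le\tr P\Im\sR=W\eta\sum_{k\text{ active}}w_k(\eta+\Im\delta_k)\le CW\eta^2 .
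\end{equation}
Therefore
\begin{align*}
2\|P(\Im\sR)P\|_{\HS}^2&=\|P\sR P\|_{\HS}^2-\Re\tr(P\sR)^2\\
&\le W\eta^2\sum_{k\text{ active}}w_k\Re\Big(1-\sum_{l\text{ active}}\cL_{kl}w_l\Big)+C\ell^6 .
\end{align*}
Since $w=(|m|^{-2}-S)\mathbf 1$, we have $\cL w=\mathbf 1+(|m|^{-2}-m^{-2})\cL\mathbf 1$. Here $\big||m|^{-2}-m^{-2}\big|\le C\eta$, and $\sum_l|\cL_{kl}|\le C\eta^{-1/2}$ by Lemma~\ref{lem:L}. Retired $l$ contribute only $O(\ve\eta^{-1/2})$ to $(\cL w)_k$. So each bracket above is $O(\sqrt\eta)$, and $\|P(\Im\sR)P\|_{\HS}^2\le C\Theta$.

Let $Q_0,Q_1,\dots$ be projections onto active blocks, and let each $\sR^\#$ be $\sR$ or $\sR^*$. The squared Hilbert--Schmidt norm of $Q_0\sR^\#Q_1\sR^\#Q_2$ is the trace of a product of two positive matrices. By \eqref{eq:ward}, both are at most $Q_1(\Im\sR)Q_1$. Using $\|\sR\|\le1$ for any further factors, we get
\begin{equation}\label{eq:HS2}
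\|Q_0\sR^\#Q_1\cdots\sR^\#Q_p\|_{\HS}^2\le C\Theta\qquad(p\ge2).
\end{equation}
This has two consequences. First, a loop with four resolvents has norm $|\cdot|_t$ at most $C\Theta/(W\eta^4)\le C\eta^{-3/2}$. Second, the martingale term of a loop with $r$ resolvents contains $r+1\ge2$ resolvents. By \eqref{eq:cov} it satisfies the hypothesis of Lemma~\ref{lem:duh} with
\begin{equation}\label{eq:sigma}
\sigma^2=\frac{C\Theta}{W^3\eta^{2r+2}},\qquad\text{so that}\qquad\sigma\le\frac{C\eta^{1/4}}{W\eta^r}.
\end{equation}

Apply Lemma~\ref{lem:duh} with $\cM=\cL$ to $\delta$, $\Lambda-\cL$ and $\Xi$. The remainders $D$ are $(\Lambda-\cL)\dot S\delta$, then $(\Lambda-\cL)\dot S(\Lambda-\cL)+I$, then $((\Lambda-\cL)\dot S)\circ\Xi+I$. The corresponding values of $|D|_t/\omega$ are at most
\[
\frac{\ell^9}{W^2\eta^3},\qquad\frac{\ell^{12}}{W^2\eta^4}+\frac{CC_1\ell^3}{W\eta^{3/2}},\qquad\frac{CC_1\ell^6}{\Theta}.
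\]
The first two tensors vanish at $t=0$. The initial value of $\Xi$ evolves into $m^{-3}\sum_a\cL_{ka}\cL_{la}\cL_{pa}$, which is $O(\eta^{-1/2})$. Since $\Theta=\ell^{20}$, we obtain for $t\le\tau$
\[
|\delta|_t\le\frac{C\ell^2}{W\eta},\qquad|\Lambda-\cL|_t\le\frac{CC_1\ell^5}{W\eta^2},\qquad|\Xi|_t\le C\eta^{-1/2}\big(1+C_1\ell^{-12}\big).
\]
For large $C_1$ and $W$, each bound is at most half of the one in \eqref{eq:loops}. The norms are continuous within a step. The components that become active at the start of a step are deterministic: they vanish, except for one entry $m^3$ of $\Xi$. Hence no bound in \eqref{eq:loops} is ever attained.
\end{proof}

\subsection{The current and its drift}

Regard $e$ as a vector in block $1$, and define
\[
J=\Im e^*Re,\qquad h_k=e^*RP_kRe,\qquad a_k=\|P_kRe\|^2,\qquad\tilde a_k=\|P_kR^*e\|^2 .
\]
Then $J_0=\eta$ and $J=\|Y^{1/2}Re\|^2=\|Y^{1/2}R^*e\|^2>0$. For $b\in\{h,a,\tilde a\}$ put $\hat b=\eta b/J$, so that $|\hat b|_t\le1$. Define $M$ by $M_0=0$ and $J\,dM=-\Im(e^*R\,dH\,Re)$. By \eqref{eq:cov} and \eqref{eq:ito},
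\begin{align}
d\log J&=dM-\tfrac12d[M]+\eta^{-1}\Im(\hat h\cdot\dot S\delta)\,dt,\label{eq:logJ}\\
d[M]&=\frac1{2W\eta^2}\Big(\hat{\tilde a}\cdot\dot S\hat a-\Re\,\hat h\cdot\dot S\hat h\Big)dt\le\frac\omega{W\eta^2}\,dt,\label{eq:QV}
\end{align}
where the dot is the bilinear product.

In the It\^o differential of $b$, the cross-variation is $B\dot Sb\,dt$, where $B$ is $\Lambda$, $K^{\mathsf T}$ or $K$ for $b=h$, $a$ or $\tilde a$ respectively. By \eqref{eq:ward}, each insertion has norm at most $\omega|\delta|_tJ/\eta^2$. Moreover
\[
\|P_qR^\#e\|^2\le\frac J{\eta w_q},\qquad\|P_qR^\#P_kR^\#e\|^2\le\frac J{\eta^3w_qw_k^2},
\]
so the martingale term of $b_k$ has quadratic variation at most $CJ^2\omega\,dt/(W\eta^4w_k^2)$. Divide by $J$ and use \eqref{eq:logJ} and \eqref{eq:QV}. As long as \eqref{eq:loops} holds, we find
\begin{equation}\label{eq:b}
d\hat b=B\dot S\hat b\,dt+D'\,dt+dN,\qquad|D'|_t\le\frac{C\ell^3\omega}{W\eta^2},\qquad\sigma=\frac C{\sqrt W\eta},
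\end{equation}
with $\sigma$ as in Lemma~\ref{lem:duh}.

For $b=h$, replace $\Lambda$ by $\cL$. This adds at most $\ell^6\omega/(W\eta^2)$ to the remainder. The initial value $\hat h(0)$ is $m^2$ on block $1$ and zero elsewhere. Lemmas~\ref{lem:L} and~\ref{lem:duh} give, outside an event of probability $e^{-c\ell^2}$,
\[
|\hat h|_t\le Ce^{-c\sqrt\eta\,t}+C\ell^2\big(\Theta^{-1/2}+\ell^6\Theta^{-1}\big)\le Ce^{-c\sqrt\eta\,t}+C\ell^{-8}.
\]
Since $n\le C\ell W\eta^2$, it follows that
\begin{equation}\label{eq:drift}
\frac{\ell^3}{W\eta^2}\int_0^n\omega|\hat h|_t\,dt\le\frac{C\ell^5}{W\eta^2}\big(\eta^{-1/2}+n\ell^{-8}\big)\le C\ell^{-2}.
\end{equation}
So the last term in \eqref{eq:logJ} and the $\hat h$ term in \eqref{eq:QV} contribute $O(\ell^{-2})$ in total.

\subsection{The quadratic variation}

We first check that the absorption $\ve$ is negligible. At an integer time $j$, let $R_j^0=(H_j-E-mP_j)^{-1}$ on the first $j$ blocks. Let $G'$ be the resolvent at $E$ of the restriction of $H_j$ to the first $j-1$ blocks. The Schur complement formula gives
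\[
\|R_j^0\|\le\|G'\|+\eta^{-1}\big(1+\|T_{j-1}\|\,\|G'\|\big)^2 .
\]
The diagonal entries have densities bounded by $C\sqrt W$, so Wegner's estimate \cite{We} gives $\PP(\|G'\|>u)\le CnW^{3/2}/u$. Take $u=\ve^{-1/9}$. On the first $j$ blocks, the inverses of $R_j$ and $R_j^0$ differ by $\ve m$. Hence, outside an event of probability $e^{-c\ell^2}$,
\begin{equation}\label{eq:weg}
\|R_j\|\le\ve^{-1/4},\qquad\|R_j-R_j^0\|\le\ve^{1/2}\quad\text{on the first $j$ blocks}\qquad(1\le j\le n).
\end{equation}
At time $j$ the Ward identity reads
\begin{equation}\label{eq:start}
K_{jj}=1+\frac{\Im\delta_j}\eta-\ve\langle RR^*P_j\rangle,\qquad\hat a_j=1-\frac{\eta\ve\|Re\|^2}J,\qquad\hat{\tilde a}_j=1-\frac{\eta\ve\|R^*e\|^2}J .
\end{equation}

Consider a step $j\ge2$, assuming \eqref{eq:loops} and \eqref{eq:weg}. At its start, $|K-\cK|_t\le C\ell^3/(W\eta^2)$ by \eqref{eq:start}. By \eqref{eq:HS1}, any loop with three resolvents has norm at most $C/\eta$. So the insertions for $K$ have norm at most $C\ell^3\omega/(W\eta^2)$. Apply Lemma~\ref{lem:duh} with $\cM=\cK$ and \eqref{eq:sigma} to $K-\cK$, stopped when its norm reaches $\ell^6/(W\eta^2)$. The quadratic remainder is at most $\ell^{12}\omega/(W\eta^2)^2$. The lemma gives $|K-\cK|_t\le C\ell^5/(W\eta^2)$, so the stopping never occurs.

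Suppose in addition that $J_{j-1}\ge\ve^{1/4}$. By \eqref{eq:start}, both $\hat a$ and $\hat{\tilde a}$ start the step at $(1,0)+O(\ve^{1/4})$. Let $\alpha(\theta)$ be the first column of $\cK$; it equals $U(t,j-1)(1,0)^{\mathsf T}$. Lemma~\ref{lem:duh} applied to \eqref{eq:b} gives
\[
|\hat a-\alpha|_t+|\hat{\tilde a}-\alpha|_t\le C\ell^{-8}.
\]
Since $\dot\cK=\cK\dot S\cK$, the main term integrates exactly:
\[
\int_0^1\alpha\cdot\dot S\alpha\,d\theta=\cK_{11}\Big|_{\theta=0}^{\theta=1}=\frac{\Sigma-v}{\Sigma-v-1}-1=1 .
\]
Therefore the first term of \eqref{eq:QV} contributes
\begin{equation}\label{eq:step}
\frac{1+O(\ell^{-6})}{2W\eta^2}=4\gamma\big(1+O(\ell^{-6})\big)
\end{equation}
during step $j$. Step $1$ contributes $O(\gamma)=O(\ell^{-20})$.

Let $\Omega$ be the event that none of the exceptional events above occurs, and that $|M_t|\le\ell^2/10$ whenever $[M]_t\le9\ell$. The exponential martingale inequality and a union bound give $\PP(\Omega^c)\le e^{-c\ell^2}$. On $\Omega$ we argue by induction on $j\le n$. If $J_i\ge\ve^{1/4}$ for all integers $1\le i<j$, then \eqref{eq:logJ}, \eqref{eq:drift} and \eqref{eq:step} give
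\[
[M]_j=4\gamma j+O(\ell^{-2})\le9\ell,\qquad\log(J_j/\eta)=M_j-2\gamma j+O(\ell^{-2}).
\]
In particular $J_j\ge e^{-\ell^2/4}=\ve^{1/4}$, which continues the induction. The $(1,n)$ block of $R_n^0$ is $\widehat G_n$. By \eqref{eq:weg} and \eqref{eq:start},
\[
\|e^*\widehat G_n\|^2=(J_n/\eta)\big(1+O(\ve^{1/4})\big).
\]
This proves Proposition~\ref{prop:main}.\qed

\section{The edge window: proof of Theorem \ref{thm:edge}}\label{sec:edge}

In this section $v=1$, and $W$ and $n$ are arbitrary. The density of $H$ on the space $\mathcal B$ of Hermitian block tridiagonal matrices is proportional to $\exp(-\frac W2\tr H^2)$. It therefore depends only on the spectrum.

\subsection{The isospectral shift}

\begin{prop}\label{prop:toda}
Fix $\alpha$, and put $p_x=\|P_x\psi_\alpha\|^2$ and $\nu_j=p_1+\dots+p_j$. For every $j$ and every bounded measurable function $\Phi$ of the eigenvalues,
\begin{equation}\label{eq:toda}
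\EE\big[\Phi\,\nu_j(1-\nu_j)\big]=W\,\EE\big[\Phi\,\nu_j(p_1-p_n)\big].
\end{equation}
\end{prop}

\begin{proof}
For a Hermitian $F$ commuting with $H$, define
\[
\pi(F)=\sum_{x,y}\sgn(y-x)P_xFP_y,\qquad X_F=[\pi(F),H].
\]
The matrix $X_F$ is Hermitian. It equals both $[\pi(F)+F,H]$ and $[\pi(F)-F,H]$, where $\pi(F)\pm F$ is block upper or lower triangular. Hence $X_F\in\mathcal B$. Since $X_F$ is a commutator with $H$, functions of the eigenvalues have zero derivative along it. We claim that, for $F=H^k$,
\begin{equation}\label{eq:div}
\dv X_F=2W\big(\tr P_nF-\tr P_1F\big).
\end{equation}

Let $(e_a)$ be an orthonormal basis of $\mathcal B$, so that $\sum_ae_aBe_a=\sum_{|x-y|\le1}\tr(BP_y)P_x$. Since $\tr(e_a[\pi(F),e_a])=0$,
\[
\dv X_F=\sum_{p+q=k-1}\sum_a\tr\big(\pi(H^pe_aH^q)(He_a-e_aH)\big).
\]
Put $u_p(x)=\tr P_xH^p$, with $u_p(0)=u_p(n+1)=0$. For given $p,q$, the terms containing $He_a$ sum to
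\begin{equation}\label{eq:half}
\sum_xu_p(x)\sum_y\sgn(y-x)\sum_{|z-x|\le1}\tr(H^qP_yHP_z).
\end{equation}
The identity $\tr(H^q[H,P_1+\dots+P_y])=0$ shows that $\tr(H^qP_{y+1}HP_y)=\tr(H^qP_yHP_{y+1})$. The nonzero terms with $y>x$ are those with $(y,z)=(x+1,x)$, $(x+1,x+1)$ and $(x+2,x+1)$. By this identity they add up to $u_{q+1}(x+1)$. Likewise the terms with $y<x$ add up to $-u_{q+1}(x-1)$. So \eqref{eq:half} equals $\{u_p,u_{q+1}\}$, where
\[
\{u,u'\}=\sum_{x=1}^nu(x)\big(u'(x+1)-u'(x-1)\big)
\]
is antisymmetric. The terms containing $-e_aH$ give the complex conjugate of \eqref{eq:half} with $p$ and $q$ exchanged. Therefore
\[
\dv X_F=2\sum_{p=0}^{k-1}\{u_p,u_{k-p}\}=2\{u_0,u_k\}=2W\big(u_k(n)-u_k(1)\big),
\]
which is \eqref{eq:div}.

On the open set where the spectrum is simple, $F=\psi_\alpha\psi_\alpha^*$ is a polynomial in $H$ whose coefficients are smooth functions of the eigenvalues. These coefficients have zero derivative along every $X_{H^k}$. So \eqref{eq:div} also holds for this $F$, and $\dv X_F=2W(p_n-p_1)$. Along $X_F$ the eigenvector moves with velocity $\pi(F)\psi_\alpha$. Hence
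\[
X_Fp_x=2p_x\Big(\sum_{y>x}p_y-\sum_{y<x}p_y\Big),\qquad X_F\nu_j=2\nu_j(1-\nu_j).
\]
The density and $\Phi$ are constant along $X_F$. Integration by parts now gives \eqref{eq:toda} for smooth $\Phi$ with compact support in $\{E_1<\dots<E_N\}$. Both sides are integrals of $\Phi$ against finite measures on this set, so the general case follows.
\end{proof}

Since $\wid(\psi_\alpha)=2\sum_{j<n}\nu_j(1-\nu_j)$ and $\nu_j(p_1-p_n)\le p_1$, every Borel set $I$ satisfies
\begin{equation}\label{eq:wd}
\EE\sum_{E_\alpha\in I}\wid(\psi_\alpha)\le2nW\,\EE\tr P_1\mathbf 1_I(H).
\end{equation}
Taking $I=\mathbb R$ gives \eqref{eq:all}.

\subsection{The spectral measure of the first block}

Let $Q_g(k)$ be the number of rooted orientable maps of genus $g$ with $k$ edges, and put $b_k=\sum_gQ_g(k)W^{-2g}$. A \emph{labelling} of a map assigns integers to its vertices so that adjacent labels differ by at most one. We use three results from map enumeration.
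\begin{enumerate}
\item[(i)] The Marcus--Schaeffer bijection \cite{CMS}. Consider rooted labelled one-face maps of genus $g$ with $k$ edges and root label $1$. There are $\frac12(k+2-2g)Q_g(k)$ of them, and $Q_g(k)$ of these have all labels positive.
\item[(ii)] The Carrell--Chapuy recurrence \cite{CC}, summed over $g$. We have $b_0=1$, $b_1=2$ and, for $k\ge2$,
\begin{align*}
(k+1)b_k={}&(8k-4)b_{k-1}+\frac{(k-1)(2k-1)(2k-3)}{W^2}\,b_{k-2}\\
&+3\sum_{i+j=k-2}(2i+1)(2j+1)b_ib_j .
\end{align*}
The planar numbers $q_k=Q_0(k)=\frac{2\cdot3^k(2k)!}{k!(k+2)!}\asymp12^k(k+1)^{-5/2}$ satisfy the same recurrence without the $W^{-2}$ term.
\item[(iii)] For a uniform rooted labelled plane tree with $k$ edges, $k^{-1/4}$ times the range of the labels is tight \cite{ChS}.
\end{enumerate}

\begin{lem}\label{lem:maps}
There is $c_0>0$ such that $b_k\le2q_k$ for $k\le c_0W^{4/5}$.
\end{lem}

\begin{proof}
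Put $\vartheta_k=Ak^{5/2}W^{-2}$. We show by induction that $b_k\le(1+\vartheta_k)q_k$ as long as $\vartheta_k\le1$. This is clear for $k\le1$. For $i+j=k-2$ and $x=(i+1)/k$,
\[
(1+\vartheta_i)(1+\vartheta_j)\le1+\vartheta_k\big(x^2+(1-x)^2+x(1-x)\big)=1+\vartheta_k-\vartheta_k\,x(1-x).
\]
So the first and third terms of the recurrence add up to at most
\[
(1+\vartheta_k)(k+1)q_k-c\,\vartheta_k12^kk^{-2}\sum_{i+j=k-2}\big((i+1)(j+1)\big)^{-1/2}.
\]
The last sum is at least $1$, so the subtracted quantity is at least $cA\,12^kk^{1/2}W^{-2}$. The second term of the recurrence is at most $C\,12^kk^{1/2}W^{-2}$. A large absolute constant $A$ closes the induction.
\end{proof}

\begin{proof}[Proof of \eqref{eq:edge}]
A pairing of the sides of a $2k$-gon is a rooted one-face map, with $k+1-2g$ vertices if its genus is $g$. By Wick's formula, $\EE\tr P_xH^{2k}$ is the sum of $W^{1-2g}$ over all such maps and all their labellings with values in $[1,n]$ and root label $x$. By (i) and Lemma~\ref{lem:maps}, for $1\le k\le c_0W^{4/5}$,
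\[
\EE\tr P_1(H^2/12)^k\le CWk^{-5/2},\qquad\mathfrak m_k:=\EE\tr(H^2/12)^k\le CnWk^{-3/2}.
\]
For $k=\lceil1/\kappa\rceil$ we have $\mathbf 1_{I_\kappa}(E)\le C(E^2/12)^k$. Together with \eqref{eq:wd}, this gives the first bound in \eqref{eq:edge}.

For the second bound, keep only $g=0$ and root labels $x\in[n/3,2n/3]$. By (i) and (iii), $\mathfrak m_k\ge cnWk^{-3/2}$ when $n\ge Ck^{1/4}$. Take $k=\lceil K/\kappa\rceil$ with $K$ a large absolute constant. Outside $I_\kappa$ we have $(E^2/12)^k\le e^{-K/2}$. So the eigenvalues outside $I_\kappa$ contribute at most $e^{-K/2}\mathfrak m_k\le\frac12\mathfrak m_{2k}$ to $\mathfrak m_{2k}$. By the Cauchy--Schwarz inequality,
\[
\EE\,\#\{\alpha:E_\alpha\in I_\kappa\}\ge\frac{\mathfrak m_{2k}^2}{4\mathfrak m_{4k}}\ge cnW\kappa^{3/2}.
\]
The hypotheses on $\kappa$ and $n$ ensure that all the moments used are in the allowed range.
\end{proof}

\begin{rem}
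The following heuristic check is not used above. A profile $\nu_j/(1-\nu_j)\propto e^{2\gamma j}$ has width $1/\gamma$. So \eqref{eq:toda} suggests $1/\gamma=2W\rho_\partial/\rho$, where $\rho_\partial$ is the density of states in the first block. As $W\to\infty$ the even moments of $\rho_\partial$ tend to $q_k$, which are the moments of $4\pi^2\rho^3$. This reproduces the constant in \eqref{eq:gamma} by an independent route. Compare the continuum relation in \cite{Gr}.
\end{rem}

\appendix
\section{Technical results}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:glue}]
(a) The resolvent identity gives $G_n^{i,B}=\big(1+g\,(i-A)\big)G_n^{A,B}$. Here $g$ is the $(1,1)$ block of the resolvent with boundary terms $i$ and $B$, so $\|g\|\le1$. Repeat this at the right end.

Call a factor $X$ \emph{harmless} if $\EE[\|X\|^{1-1/W}\mid\mathcal F]\le W^C$, where $\mathcal F$ is generated by the blocks that are kept. By Jensen's inequality, such a factor changes $F_s$ upward by at most $C\log W$.

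(b) Let $R$ be the resolvent defining $G_n^{A,B}$. Then $G_n^{A,B}=-R(1,1)H_{12}\,G_{n-1}^{0,B}$, where the last factor refers to the blocks $2,\dots,n$. The factor $R(1,1)H_{12}$ is harmless: integrate first over $V_1$ using \eqref{eq:apriori}, then over $T_1$. The same applies at the right end. This settles $n\le4$, and reduces $G_{n+4}^{A,B}$ to $G_{n+2}^{0,0}$.

Now let $A=0$. The equations for the first block row of $R$ give
\[
G_n^{0,B}=-\big(R(1,1)H_{12}+iR(1,2)\big)G_{n-1}^{i,B},\qquad R(1,2)=\big(1-R(1,1)(V_1-E)\big)H_{21}^{-1}.
\]
The prefactor has norm at most $(1+\|R(1,1)\|)(1+\|V_1-E\|)(\|T_1\|+\|T_1^{-1}\|)$. It is harmless by \eqref{eq:apriori} and H\"older's inequality in $V_1$. Doing this at both ends reduces $G_{n+2}^{0,0}$ to $G_n^{i,i}$.

(c) Splitting a chain at an interior block $k$ gives
\begin{equation}\label{eq:split}
G^{A,B}=G^{A,0}_{\rm left}\,H_{k-1,k}\,(V_k-B')^{-1}H_{k,k+1}\,G^{0,B}_{\rm right},
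\end{equation}
where $B'$ does not depend on $V_k$. The product of the three middle factors is harmless. Use (a) to replace $\st_{n+n'+5}$ by $4\|G^{0,0}_{n+n'+5}\|$, and split at $k=n+3$. Then reduce the two independent pieces as in (b).

(d) We first show that, for unit vectors $x,y$ and any matrix $B'$,
\begin{equation}\label{eq:anti}
\EE\log|x^*(V_1-B')^{-1}y|\ge-C\log W-C\log(2+\|B'\|).
\end{equation}
Compress $(V_1-B')^{-1}$ to a two-dimensional subspace containing $x$ and $y$. The result is $Z^{-1}$, where $Z$ is a $2\times2$ GUE matrix minus an independent matrix. By \eqref{eq:apriori} for the complementary minor, $\EE\log(2+\|Z\|)\le C\log W+C\log(2+\|B'\|)$. Now
\[
|x^*Z^{-1}y|\ge|x^*\operatorname{adj}(Z)y|\,/\,\|Z\|^2 .
\]
On $2\times2$ matrices the adjugate is linear and preserves the GUE law. So the real or the imaginary part of $x^*\operatorname{adj}(Z)y$ is conditionally Gaussian with variance at least $v/(2W)$. This proves \eqref{eq:anti}.

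Apply \eqref{eq:split} to $n+n'+3$ blocks with $A=B=i$ and $k=n+2$. Let $\mathcal F$ be generated by the first $n$ and the last $n'$ blocks. Integrating over $V_{k\pm1}$ with \eqref{eq:apriori} gives $\EE[\log(2+\|B'\|)\mid\mathcal F]\le C\log W$. Moreover
\[
G_{n+1}^{i,0}=-G_n^{i,B''}H_{n,n+1}(V_{n+1}-E)^{-1},\qquad B''=H_{n,n+1}(V_{n+1}-E)^{-1}H_{n+1,n},
\]
where $B''$ is Hermitian and independent of $\mathcal F$. By (a) and \eqref{eq:apriori},
\[
\EE\big[\log\|G^{i,0}_{n+1}H_{k-1,k}\|\bigm|\mathcal F\big]\ge\log\st_n-C\log W .
\]
The same holds for the right piece. Apply \eqref{eq:anti} to $V_k$, with $x$ and $y$ the top singular vectors of the two outer products. We obtain
\[
\EE[\log\st_{n+n'+3}\mid\mathcal F]\ge\log\st_n+\log\st_{n'}-C\log W,
\]
where $\st_n$ and $\st_{n'}$ refer to the two independent end pieces. Jensen's inequality gives (d).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:L}]
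Write $m^{-2}-v=2\cosh\zeta$ with $\Re\zeta>0$ and $|\Im\zeta|\le\pi$. Since $|m|^{-2}=v+2+\ve$, we have $|2\cosh\zeta|^2\ge4+c\eta^2$. For small $\eta$, moreover, $2\cosh\zeta-2=\pm2i\Sigma^{3/2}\eta\,(1+O(\eta))$. Together these give $\Re\zeta\asymp|\zeta|\asymp\sqrt\eta$ in all cases.

Put $c_l=\cosh((l-\frac12)\zeta)$. The function $|1+e^{-z}|$ is bounded below on a sector $\Re z\ge c|z|$, so $|c_l|\asymp e^{l\Re\zeta}$. Also $c_0=c_1$ and $c_{l+1}+c_{l-1}=2c_l\cosh\zeta$. By induction, $|c_{l-1}/c_l|\le1$.

In step $1$ the claim is clear. Consider time $j-1+\theta$ in step $j\ge2$. A column $x$ of $\cL$ with active index solves the homogeneous equations in rows $1,\dots,j-2$. Since $S_{11}=v+1$, this forces $x_l=x_{j-1}c_l/c_{j-1}$ for $l\le j-1$. With $q=c_{j-1}/c_j$, the active part of $\cL$ is therefore
\[
\begin{pmatrix}1/q&-\theta\\-\theta&m^{-2}-v\theta\end{pmatrix}^{-1}=\frac1{m^{-2}-v\theta-q\theta^2}\begin{pmatrix}q(m^{-2}-v\theta)&q\theta\\q\theta&1\end{pmatrix}.
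\]
The denominator has modulus at least $\Sigma-v-1=1$. So the active entries are bounded, the retired ones decay as claimed, and the dormant ones vanish.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:duh}]
Duhamel's formula gives
\[
F(t)-U(t,t_0)^{\otimes r}F(t_0)=\int_{t_0}^tU(t,u)^{\otimes r}\big(D\,du+dN\big).
\]
Let $k$ be active at time $t$. By \eqref{eq:U}, $U_{kl}(t,u)=0$ if $l$ is retired at time $u$. Dormant indices do not contribute, by assumption. Column $l$ of $S(t)-S(u)$ is nonnegative, is supported within distance one of $l$, and has sum at most $w_l(u)$. Hence, for $l$ active at time $u$,
\[
w_k(t)\,|U_{kl}(t,u)|\le Ce^{-c(t-u)/\lambda}\,w_l(u).
\]
Here we used Lemma~\ref{lem:L} or the boundedness of $\cK$. This gives the last assertion of the lemma. Since $\int_{t_0}^te^{-c(t-u)/\lambda}\omega(u)\,du\le C\lambda\ell^2$, it also bounds the drift.

For the martingale, divide each step into $O(\ell^2)$ intervals on which every $w_k$ varies by a factor of at most two. If $t$ lies in the interval with right endpoint $t'$, then
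\[
\int_{t_0}^tU(t,u)^{\otimes r}dN=U(t,t')^{\otimes r}\int_{t_0}^tU(t',u)^{\otimes r}dN .
\]
By \eqref{eq:U}, $U(t,t')^{\otimes r}$ is bounded from $|\cdot|_{t'}$ to $|\cdot|_t$. Stopped at $\tau$, each weighted active component of the last integral is a martingale in $t$ with quadratic variation at most $C\sigma^2\lambda\ell^2$. By the exponential martingale inequality, its supremum is at most $C\ell^2\lambda^{1/2}\sigma$ outside an event of probability $4e^{-4\ell^2}$. A union bound over the components and the $O(n\ell^2)$ intervals completes the proof.
\end{proof}

\end{document}
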